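# Single L-values as Mahler measures of integer polynomials: the strong Chinburg conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every positive rational combination of the numbers $\operatorname{Re}\big(\mathrm{Li}_{n+1}(\xi)/(\pi i)^n\big)$, with $\xi$ a root of unity, is a rational multiple of the Mahler measure of a polynomial with integer coefficients in $n+1$ variables. Here "positive" refers to the value of the combination, not to its coefficients. In particular, each zeta value and Dirichlet L-value in Lalín's $n$-variable formulas can be isolated, and the strong form of Chinburg's conjecture holds for every conductor and every weight.

## 1. Introduction

The Mahler measure $\mathrm m(P)$ of a nonzero rational function $P$ is the mean of $\log|P|$ over the unit torus.

### Previous results

Lalín [L] computed the Mahler measures of three families in arbitrarily many variables. For example,
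$$\mathrm m\Big(1+z\prod_{j=1}^{2k}\frac{1-x_j}{1+x_j}\Big)=\sum_{h=1}^k r_{k,h}\frac{\zeta(2h+1)}{\pi^{2h}}$$
with explicit positive rationals $r_{k,h}$. An odd number of factors gives a combination of the numbers $L(\chi_{-4},2h)/\pi^{2h-1}$. Clearing denominators gives integer polynomials with the same measures. These formulas mix different weights, except in a few small cases, the highest being $93\zeta(5)/\pi^4$. Lalín, Nair and Roy [LNR] and Nair [N] found further families involving other characters.

Chinburg [C] asked whether, for every odd quadratic character $\chi_{-f}$ and every $k\ge1$, one can solve
$$\mathrm m(P)=r\,L'(\chi_{-f},1-2k),\qquad r\in\mathbb Q^\times .$$
The *weak* Chinburg conjecture allows $P\in\mathbb Q(x_1,\dots,x_{2k})$. The *strong* one requires $P\in\mathbb Z[x_1,\dots,x_{2k}]$.

- For $k=1$ the strong conjecture was known for 18 conductors, through work of Smyth [S], Ray [R], Boyd and Rodriguez-Villegas, and Liu and Qin. Hokken, Mehrabdollahei and Ringeling [HMR] list these and give eight more numerical examples.
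- Guo and Tao [GT] proved the weak conjecture for all $f$ and $k$. For $k=1$ they also obtained $P\in\mathbb Q[x,y]$. As they note, this does not give the strong conjecture, because clearing denominators adds the logarithm of an integer.

### New results

For $n\ge1$ let $\mathcal W_n$ be the $\mathbb Q$-span of the numbers $\operatorname{Re}\big(\mathrm{Li}_{n+1}(\xi)/(\pi i)^n\big)$, where $\xi$ runs over all roots of unity.

**Theorem 1.** *For every $w\in\mathcal W_n$ with $w>0$ there are a nonzero $P\in\mathbb Z[x_1,\dots,x_{n+1}]$ and an integer $K\ge1$ with $\mathrm m(P)=Kw$.*

**Corollary 2.** *Let $n\ge1$, and let $\chi$ be a real primitive Dirichlet character, possibly trivial, with $\chi(-1)=(-1)^n$. There are $P\in\mathbb Z[x_1,\dots,x_{n+1}]$ and $r\in\mathbb Q^\times$ with $\mathrm m(P)=rL'(\chi,-n)$. In particular:*

1. *The strong Chinburg conjecture holds for all $f$ and all $k$.*
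2. *For every $k\ge1$, a positive rational multiple of $\zeta(2k+1)/\pi^{2k}$ is the Mahler measure of an integer polynomial in $2k+1$ variables.*

*Proof.* If $\chi$ has conductor $f$, the functional equation gives
$$L'(\chi,-n)=\frac{n!\,f^n}{2(2\pi i)^n}\sum_{a\bmod f}\chi(a)\,\mathrm{Li}_{n+1}(e^{2\pi ia/f}).$$
This real number lies in $\mathcal W_n$. It is nonzero because the sum is a Gauss sum times $L(\chi,n+1)$. Apply Theorem 1 to its absolute value. ∎

The proof is an existence proof. It gives no degree bounds, and the polynomials are not claimed to be irreducible.

### Method

With polynomials, Mahler measures can be added but not subtracted. We therefore study the convex cone they generate. We show that every normalized positive functional on a suitable part of this cone is strictly positive at $w$, and conclude by the Hahn–Banach theorem.

Two devices that we use also appear in [GT]: fixing the sign in Jensen's formula by adding a dominating function, and isolating one embedding of a number field by weak approximation. There the auxiliary terms are removed by division, which is not available here. The rounding argument in Lemma 5 is in the spirit of Fekete and Szegő.

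Apart from textbook facts, we use only Davenport's theorem [D]: for every $A>0$,
$$\sup_{|z|=1}\Big|\sum_{d\le x}\mu(d)z^d\Big|\ll_A x(\log x)^{-A}\qquad(x\ge2).\tag{1}$$

Throughout, $n\ge1$ is fixed and $\mathbb T$ is the unit circle. Integrals with no measure indicated are means over a torus.

## 2. The cone of Mahler measures

Put
$$\mathcal C=\{r\,\mathrm m(P):\ r\in\mathbb Q_{\ge0},\ 0\ne P\in\mathbb Z[x_1,\dots,x_{n+1}]\}\subset[0,\infty).$$
Since $\mathrm m(PQ)=\mathrm m(P)+\mathrm m(Q)$, this set is closed under addition. Write $x\preceq y$ if $y-x\in\mathcal C$. Theorem 1 asserts that $w\in\mathcal C$.

Let $E$ be a number field and $Q$ a nonzero Laurent polynomial over $\mathcal O_E$ in at most $n+1$ variables. Taking the norm of $Q$ shows that
$$\sum_{\sigma:E\to\mathbb C}\mathrm m(Q^\sigma)\in\mathcal C.\tag{2}$$

For $0\ne\mathbf e\in\mathcal C$, consider the $\mathbb Q$-vector space
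$$V=\{x\in\mathbb R:\ \pm x\preceq r\mathbf e\text{ for some }r\in\mathbb Q\}.$$
A *state* is a $\mathbb Q$-linear map $\lambda:V\to\mathbb R$ with $\lambda(\mathbf e)=1$ and $\lambda\ge0$ on $V\cap\mathcal C$. If $\pm x\preceq y$ and $y\in V$, then $x\in V$ and $|\lambda(x)|\le\lambda(y)$.

**Lemma 3.** *If $w\in V$ and $\lambda(w)>0$ for every state $\lambda$, then $w\in\mathcal C$.*

*Proof.* Put $p(x)=\inf\{r\in\mathbb Q:x\preceq r\mathbf e\}$. This is a sublinear function on $V$. It is finite because $p(x)\ge x/\mathbf e$, and $p(\pm\mathbf e)=\pm1$.

The Hahn–Banach theorem, whose proof works over $\mathbb Q$, gives a $\mathbb Q$-linear $\lambda\le p$ with $\lambda(-w)=p(-w)$. The inequality $\lambda\le p$ makes $\lambda$ a state. Hence $p(-w)<0$, so $r\mathbf e\preceq w$ for some rational $r>0$. ∎

## 3. Subtracting the logarithm of an integer

The numbers $\beta_k=2\cos(2\pi k/7)$, $k=1,2,3$, are the roots of $x^3+x^2-2x-1$. They are approximately $1.247$, $-0.445$ and $-1.802$. Put
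$$E=\mathbb Q(\beta_1),\qquad \gamma=-1/\beta_2>1 .$$
Then $\gamma$ is a unit whose other two conjugates have modulus less than $1$.

**Proposition 4.** *For every integer $q\ge1$ there is $r\in\mathbb Q$ with $\log q\preceq r\log\gamma$.*

*Proof.* Let $z_\pm$ be the roots of $z^2-4xz+1$, and put
$$k(z)=(1+z^2)(s+tz^2)-z^2,\qquad Q(x)=k(z_+)k(z_-),$$
$$P_{s,t}(x,y)=\big(y-z_+k(z_+)\big)\big(y-z_-k(z_-)\big)\in\mathbb Z[s,t,x,y].$$
The polynomial $Q$ has degree at most $4$. Its coefficient of $x^4$ is $256st$, and $Q(0)=k(i)k(-i)=1$.

For $|x|\le1$ both roots have modulus less than $5$. For $|x|\ge1$ we label them so that $|z_+|>3$. Then $z_-=1/z_+$ is holomorphic on $|x|\ge1$, including at infinity, where $z_-\sim1/(4x)$. We evaluate $\mathrm m(P_{s,t})$ in two regimes.

First let $(s,t)$ be close to $(1,0)$, so that $|k(z)-1|<\frac12$ for $|z|\le5$. Then $Q$ has no zero in $|x|\le1$, so $\mathrm m(Q)=0$. On $\mathbb T$ we have $|z_+k(z_+)|>1>|z_-k(z_-)|$. Jensen's formula and the mean value property at infinity give
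$$\mathrm m(P_{s,t})=\mathrm m(Q)-\int\log|z_-k(z_-)|=\log4-\log|s|.\tag{3}$$

Next let $|t|$ be large and $s/t$ close to $1$. Then $k/t$ is close to $(1+z^2)^2$ and $Q/t^2$ is close to $256x^4$. Both $|z_\pm k(z_\pm)|$ exceed $1$ on $\mathbb T$, and all zeros of $Q$ lie in the unit disc. Hence
$$\mathrm m(P_{s,t})=\mathrm m(Q)=\log|256st|.\tag{4}$$

The logarithmic embeddings of the totally positive units of $E$ form a lattice in the trace-zero plane. There are arbitrarily large integers $a$ for which $a(2,-1,-1)\log2$ is as close as we wish to this lattice. So we can choose a large $a>6$ and a totally positive unit $\varepsilon$, with conjugates $\varepsilon',\varepsilon''$, such that $4^{-a}\varepsilon$, $2^a\varepsilon'$ and $2^a\varepsilon''$ are all close to $1$.

Take $s=4^a\varepsilon^2$ and $t=\varepsilon^3$. Formula (4) applies at the identity embedding, and (3) applies at the other two. By (2),
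$$7\log\varepsilon-(2a-12)\log2\in\mathcal C.$$
For large $K$, applying (2) to $x-\gamma^K/\varepsilon$ gives $\log\varepsilon\preceq K\log\gamma$. This proves the case $q=2$.

For general $q$, choose positive integers $q',a$ with $s=qq'/2^a$ close to $1$. Then $4^aP_{s,0}\in\mathbb Z[x,y]$, and (3) gives $\log q\preceq\log qq'\preceq(3a+2)\log2$. ∎

## 4. Two approximations to the function $z$

An *integral logarithm* is a function on the open unit disc given as a finite sum
$$\ell(z)=\sum_\alpha r_\alpha\log\frac{A_\alpha(z)}{A_\alpha(0)}=\sum_{h\ge1}c_hz^h .$$
Here $r_\alpha\in\mathbb Q$, each $A_\alpha\in\mathbb Z[z]$ has no zero in $|z|<1$, and $A_\alpha(0)=2^{a_\alpha}$ with $a_\alpha\in\mathbb Z_{\ge0}$.

The *cost* of this presentation is $c(\ell)=\sum|r_\alpha|a_\alpha$. We call $\ell$ *regular* if no $A_\alpha$ vanishes on $\mathbb T$. For a power series without constant term, put $\|\sum c_hz^h\|=\sum h^n|c_h|$.

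**Lemma 5.** *There are regular integral logarithms $\ell_\nu$ with $\|\ell_\nu-z\|\to0$ and $c(\ell_\nu)\to0$.*

*Proof.* Let $\varphi_q\in L^2(\mathbb T)$ be the logarithm of the modulus of the $q$-th cyclotomic polynomial. It has mean zero. For $q_0\ge1$, let $\mathcal K$ be the closed convex cone generated by the $\varphi_q$ with $q>q_0$. This cone is weakly closed.

As the prime $p$ tends to infinity, $\varphi_{pq}(z)=\varphi_q(z^p)-\varphi_q(z)$ tends weakly to $-\varphi_q$. So $\mathcal K$ contains every $-\varphi_q$. It therefore contains every $-\varphi_{pq}$, and in the limit every $\varphi_q$. Consequently it contains the functions
$$-\sum_{d\mid k!}\frac{\mu(d)}d\log|1-z^d|=\operatorname{Re}\sum_{(h,k!)=1}\frac{z^h}h$$
and their $L^2$ limit $\operatorname{Re}z$.

Fix $\delta>0$. Using this fact for two values of $q_0$, we find an integer $M\geq 1$ and *coprime* products of cyclotomic polynomials $C_1,C_2$, with $C_j(0)=1$, such that
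$$g_j=\tfrac1M\log|C_j|-\operatorname{Re}z$$
has $L^2$ norm less than $\delta$. The function $g=\max(0,g_1,g_2)$ is continuous, is invariant under $z\mapsto\bar z$, and has mean less than $2\delta$. Choose $p\in\mathbb R[z]$ with $\operatorname{Re}p>g$ on $\mathbb T$ and $p(0)=a\log2<3\delta$, where $a\in\mathbb Q_{>0}$. Replacing the $C_j$ by powers, we may assume $aM\in\mathbb Z$.

Let $H_1$ and $H_0$ be Taylor polynomials of high order of $e^{p+z}$ and $e^p$. They have no zeros in the closed unit disc, they take the value $2^a$ at $0$, and
$$|H_1|^M>|C_j|\ \text{ and }\ |H_0|>1\ \text{ on }\mathbb T,\qquad \|\log(H_1/H_0)-z\|<\delta .$$

By coprimality, for each $K\ge1$ we can write
$$H_1^{MK}=2^{aMK}C_1^K+z\,(U_1C_1^K+U_2C_2^K)$$
with $U_j\in\mathbb R[z]$ of degree less than $dK$, where $d$ is independent of $K$. Round the coefficients of $U_1$ and $U_2$ to integers. The right side becomes a polynomial $A\in\mathbb Z[z]$ with $A(0)=2^{aMK}$.

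Choose $\rho>1$, independent of $K$, such that $H_1$ has no zero in $|z|\le\rho$ and $\rho^d|C_j|<|H_1|^M$ on $|z|=\rho$. On that circle
$$|A-H_1^{MK}|\le dK\rho^{dK}\max_j|C_j|^K .$$
Thus $A/H_1^{MK}\to1$ uniformly on $|z|\le\rho$.

In the same way, rounding the coefficients of $H_0^{MK}$ gives $B\in\mathbb Z[z]$ with $B(0)=2^{aMK}$ and $B/H_0^{MK}\to1$ uniformly on a disc of radius greater than $1$. For large $K$, the integral logarithm $\ell=\frac1{MK}\log(A/B)$ is regular, $\|\ell-z\|<2\delta$, and $c(\ell)=2a<9\delta$. ∎

We fix such a sequence $\ell_\nu$. The second approximation is
$$M_D(z)=-\sum_{d\le D}\frac{\mu(d)}d\log(1-z^d).$$
It has cost zero but is not regular.

**Lemma 6.** *For $A>0$, $D\ge2$ and $|z|<1$,*
$$|M_D(z)-z|\ll_A(\log D)^{-A}\log\frac1{1-|z|}.$$

*Proof.* By (1) and partial summation, $R_D(z)=\sum_{d>D}\mu(d)z^d/d$ converges uniformly on $\mathbb T$ and is $O_A((\log D)^{-A})$ there. Schwarz's lemma gives $R_D(z)\ll_A|z|(\log D)^{-A}$ in the disc. By Möbius inversion, $z-M_D(z)=\sum_{h\ge1}R_D(z^h)/h$. ∎

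## 5. Mahler measures with a prescribed sign pattern

Fix a positive integer $N$ divisible by $28$, and let $\mu_N$ be the group of $N$-th roots of unity. Put
$$F=\mathbb Q(\mu_N),\qquad F^+=F\cap\mathbb R,\qquad G=\operatorname{Gal}(F/\mathbb Q(i)).$$
Restriction identifies $G$ with $\operatorname{Gal}(F^+/\mathbb Q)$. For $(h,N)=1$, let $\sigma_h$ be the automorphism of $F$ with $\sigma_h\eta=\eta^h$ on $\mu_N$, and put $h^*=\chi_{-4}(h)h$. Implied constants may depend on $n$ and $N$.

**Lemma 7.** *Let $Q_\alpha\in\mathcal O_F[u_1^{\pm1},\dots,u_n^{\pm1}]$ be finitely many nonzero elements, let $r_\alpha\in\mathbb Q$, and put $\Phi_\sigma=\sum_\alpha r_\alpha\log|Q_\alpha^\sigma|$. Then*
$$\sum_{\sigma\in G}\int|\Phi_\sigma|+\sum_{\sigma\in G}\sum_\alpha|r_\alpha|\,\mathrm m(Q_\alpha^\sigma)\in\mathcal C .$$

We call the double sum the *overhead*.

*Proof.* We may assume $r_\alpha\in\mathbb Z$. Put $U_\pm=\prod_{\pm r_\alpha>0}Q_\alpha^{|r_\alpha|}$. Jensen's formula in $y$ gives
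$$2\,\mathrm m(U_+^\sigma+yU_-^\sigma)=\int|\Phi_\sigma|+\mathrm m(U_+^\sigma U_-^\sigma).$$
Complex conjugate polynomials have the same measure, so (2) gives the result. ∎

### The operator $\ell[f]$

Let $\ell=\sum_{h\ge1}c_hz^h$, and let $f=\sum_ka_ku^k$ be a Laurent polynomial over $F$ in any number of variables. Define
$$\ell[f]=\sum_k\sum_{\eta\in\mu_N}\frac{\operatorname{Tr}_{F/\mathbb Q}(a_k/\eta)}N\,\ell(\eta u^k)=\sum_{(h,N)=1}c_h\,f^{\sigma_h}(u^h).\tag{5}$$
Here $u^h$ means that every variable is raised to the power $h$. The two expressions agree because $\frac1N\sum_\eta\operatorname{Tr}(a/\eta)\eta^h$ equals $\sigma_h(a)$ if $(h,N)=1$, and equals $0$ otherwise, including for $h=0$.

For $\ell(z)=z$ we have $\ell[f]=f$. If the $c_h$ are real and $f$ is real on the torus, then so is $\ell[f]$.

Let $\ell$ be an integral logarithm. By the first expression in (5), the family $\operatorname{Re}\ell[f^\sigma]$ has the form required in Lemma 7, with polynomials $A_\alpha(\eta u^k)$. The constants $\log A_\alpha(0)$ cancel in the sum over $\eta$.

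Let $\mathcal R$ be the $\mathbb Q$-span of the logarithms of the positive integers. For regular $\ell$, the overhead of this family has two properties.

- If $f$ has no constant term, it equals $r\log2$ with $r\in\mathbb Q$ and $0\le r\ll_fc(\ell)$. Indeed $\mathrm m(A_\alpha(\eta u^k))=a_\alpha\log2$ for $k\ne0$.
- In general it lies in $\mathcal R$, because a constant term contributes logarithms of norms.

Suppose $Z_1,\dots,Z_j\subset\mu_N$ are nonempty, $j\le n$, and $f(u_1,\dots,u_j)$ vanishes whenever some $u_k\in Z_k$. Then $f^{\sigma_h}(u^h)$ vanishes there too, and its mixed derivative in the $j$ angles is $O_f(h^n)$. Hence, on the torus,
$$|\ell[f]|\ll_f\|\ell\|\prod_{k\le j}\operatorname{dist}(u_k,Z_k).\tag{6}$$

Now let $s\in F[u^{\pm1}]$ be real on $\mathbb T$ with no constant term. Let $\epsilon$ be a $\pm1$-valued step function on $\mathbb T$ with jumps in $\mu_N$. The integral of $u^k$ over the arc from $p$ to $q$ is $(q^k-p^k)/(2\pi ik)$. It follows that $v=\pi\int\epsilon s$ lies in $F^+$ and that
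$$\int\epsilon(u)\,s^{\sigma_h}(u^h)=\frac{\sigma_h(v)}{\pi h^*}.\tag{7}$$
We therefore define, for $v\in F^+$,
$$T_j(\ell,v)=\sum_{(h,N)=1}\frac{c_h\,\sigma_h(v)}{(\pi h^*)^j}.$$
This is $\mathbb Q$-linear in $v$.

### Waves

Call $s\in F[u^{\pm1}]$ a *wave* if it is real on $\mathbb T$, has no constant term, and there is $Z\subset\mu_N$ such that, for each $\sigma\in G$, the zeros of $s^\sigma$ on $\mathbb T$ are simple and form the set $\sigma Z$.

Let $f=s_1(u_1)\cdots s_j(u_j)$ be a product of waves, with $1\le j\le n$. Apply (6) to $\ell-z$, and then use (7). If $\ell$ is regular and $\|\ell-z\|$ is small enough in terms of $f$, we obtain, for all $\sigma\in G$,
$$\operatorname{sgn}(f^\sigma)\,\ell[f^\sigma]\ge\tfrac12|f^\sigma|,\qquad \int|\ell[f^\sigma]|=T_j\Big(\ell,\ \pi^j\!\int|f^\sigma|\Big).\tag{8}$$

We need one particular wave. For $u=e^{i\theta}$ put $c=\cos\theta+\sin\theta$. The powers $c,c^2,c^3,c^4$ have means $0,1,0,\frac32$. So
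$$(c-1)\big((2c+3)^3+3\big)=8c^4+28c^3+18c^2-24c-30$$
has mean zero. The second factor is positive, so this is a wave over $\mathbb Q(i)$ with $Z=\{1,i\}$.

Let $s_*$ be its positive rational multiple with $\pi\int|s_*|=1$, and put $\epsilon_*=\operatorname{sgn}s_*$. Since $\epsilon_*=1$ exactly on a quarter circle, every integrable $g$ satisfies
$$\int\epsilon_*(u)\,g(u^4)=-\tfrac12\int g.\tag{9}$$

Fix $t_1\in F^+$ with $t_1<0$ and all other conjugates positive. Put $v_*=\sum_{\sigma\in G}(1+|\sigma t_1|)\in F^+$.

**Lemma 8.** *There is $\delta_0\in(0,1)$ with the following property. For each $v\in F^+$ there is a rational $R>0$ such that, for $0\le j\le n$ and all regular $\ell,\ell'$ with $\|\ell-z\|,\|\ell'-z\|\le\delta_0$,*
$$\pm2\,T_j(\ell,v)\preceq R\,T_n(\ell',v_*)+\rho\qquad\text{for some }\rho\in\mathcal R .$$
*If $j\ge1$, one can take $\rho=r\log2$ with $r\in\mathbb Q$ and $0\le r\ll_vc(\ell)+c(\ell')$.*

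*Proof.* Put
$$f_j=\prod_{k\le j}s_*(u_k)\prod_{j<k\le n}(u_k^4+u_k^{-4}-2),\qquad \epsilon=\prod_{k\le n}\epsilon_*(u_k).$$
By (7) and (9), $\int\epsilon\,\ell[vf_j]=T_j(\ell,v)$. For $t\in\{1,t_1\}$ consider
$$\Phi_\sigma=R\,\ell'[\sigma(t)f_n]\pm\ell[\sigma(v)f_j].$$
By (6) and (8), $|\Phi_\sigma|=\operatorname{sgn}(\sigma t)\,\epsilon\,\Phi_\sigma$ if $\delta_0$ is small and $R$ is large. Lemma 7 gives
$$R\,T_n\Big(\ell',\sum_\sigma|\sigma t|\Big)\pm\sum_\sigma\operatorname{sgn}(\sigma t)\,T_j(\ell,\sigma v)+\text{overhead}\in\mathcal C.$$
Add the relations for $t=1$ and $t=t_1$, taken with opposite signs. All terms $T_j(\ell,\sigma v)$ with $\sigma\ne1$ cancel. ∎

### The choice of $\mathbf e$

Fix a large integer $a_*\ge2$ and put
$$\ell_*(z)=-2^{a_*}\log(1-2^{-a_*}z).$$
We require that $\|\ell_*-z\|\le\delta_0$ and that (18) below holds. Both conditions depend only on $n$, $N$ and $t_1$.

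By Lemma 8 with $v=0$, we have $T_n(\ell_*,v_*)+r_*\log2\in\mathcal C$ for some $r_*\in\mathbb Q$. From now on, $V$ and its states refer to
$$\mathbf e=\log\gamma+T_n(\ell_*,v_*)+r_*\log2 .$$
We have $0\preceq\log\gamma\preceq\mathbf e$, so $\log\gamma\in V$. Proposition 4 gives $\mathcal R\subset V$, and hence $T_n(\ell_*,v_*)\in V$.

Lemma 8 with $\ell'=\ell_*$ now shows that $V$ contains all $T_j(\ell_*,v)$ and, for large $\nu$, all $T_j(\ell_\nu,v)$, where $0\le j\le n$.

## 6. The structure of states

Let $\lambda$ be a state. By Lemma 8 with $\ell'=\ell_*$, the sequence $\lambda(T_n(\ell_\nu,v))$ is bounded for each $v$. Since $F^+$ is finite-dimensional, we can pass to a subsequence along which
$$\Psi(v)=\lim_\nu\lambda\big(T_n(\ell_\nu,v)\big)$$
exists for all $v\in F^+$. Every $\mathbb Q$-linear map $F^+\to\mathbb R$ is a real combination of the embeddings, so
$$\Psi(v)=\sum_{\tau\in G}\kappa_\tau\,\tau(v),\qquad\kappa_\tau\in\mathbb R .$$

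**Proposition 9.** *Let $p_N$ be the least prime not dividing $N$. Then*
$$\sum_{\tau\ne1}|\kappa_\tau|\le16\,p_N^{-1/2}\,\kappa_1 .$$

*Proof.* Let $s$ be a wave, and put $f=s(u_1)s_*(u_2)\cdots s_*(u_n)$. Apply Lemma 7 and (8) to $\ell_\nu[f^\sigma]$. Since $c(\ell_\nu)\to0$,
$$\Psi\Big(\sum_{\sigma\in G}\pi\int|s^\sigma|\Big)\ge0.\tag{10}$$

*Step 1: prescribing the conjugates of a wave.* Let $I$ be the half circle $-\pi/N<\theta<\pi-\pi/N$. Call $Z\subset\mu_N$ *admissible* if both $Z\cap I$ and $Z\setminus I$ have odd cardinality. Fix such a $Z$.

For each $\sigma\in G$ choose $\varepsilon_\sigma:Z\to\{\pm1\}$ so that $\varepsilon_\sigma(p)$ alternates as $\sigma p$ runs through $\sigma Z$ in cyclic order. There are two choices for each $\sigma$. For $\sigma=1$ take the one with $\sum_{p\in Z\cap I}\varepsilon_1(p)=1$.

Let $\mathcal E_\sigma$ be the set of real trigonometric polynomials of mean zero whose zeros are simple and form the set $\sigma Z$, and whose derivative at $\sigma p$ has sign $-\varepsilon_\sigma(p)$. Write $\tilde g$ for the primitive of $g$, with respect to $\theta$, of mean zero. Computing the total variation of $\tilde g$ gives
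$$\pi\int|g|=\sum_{p\in Z}\varepsilon_\sigma(p)\,\tilde g(\sigma p)\qquad(g\in\mathcal E_\sigma).$$

The set $\mathcal E_\sigma$ is nonempty. A product $W=\pm\prod_{p}\sin\frac12(\theta-\arg\sigma p)$ has the required zeros and signs. Let $P_+$ and $P_-$ be strictly positive trigonometric polynomials concentrated near points where $W>0$ and $W<0$ respectively. Then
$$g=W\Big(\frac{P_+}{\int_0^{2\pi}WP_+\,d\theta}-\frac{P_-}{\int_0^{2\pi}WP_-\,d\theta}\Big)\in\mathcal E_\sigma .$$
For $\sigma=1$ we may use the initial and final endpoints of $I$ as these two points. Then $\tilde g|_Z$ is, up to an additive constant, as close as we wish to the indicator function of $I$.

Every tuple $(g_\sigma)\in\prod_\sigma\mathcal E_\sigma$ is a limit of tuples $(s^\sigma)$, where $s$ is a wave of bounded degree with $s^\sigma\in\mathcal E_\sigma$. Indeed, in the basis $\cos k\theta,\sin k\theta$ with $1\le k\le d$, vanishing on $Z$ is a linear system over $F^+$. Its conjugate by $\sigma$ expresses vanishing on $\sigma Z$. The field $F^+$ is dense in $\mathbb R^G$, and the remaining conditions are open.

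Passing to the limit in (10) gives
$$\sum_{\tau,\sigma\in G}\kappa_\tau\sum_{p\in Z}\varepsilon_\sigma(p)\,\tilde g_{\tau\sigma}(\tau\sigma p)\ge0 .$$
Scale the $g_\sigma$ with $\sigma\ne1$ to zero, and concentrate $g_1$ as above. Since $\sum_p\varepsilon_\sigma(p)=0$, we obtain
$$\sum_\tau\kappa_\tau\Delta_\tau\ge0,\qquad\text{where }\ \Delta_\tau=\sum_{p\in Z\cap I}\varepsilon_{\tau^{-1}}(p).$$
Here $\Delta_1=1$, and the signs of the other $\Delta_\tau$ can be chosen independently. Therefore
$$\sum_{\tau\ne1}|\kappa_\tau|\,|\Delta_\tau|\le\kappa_1.\tag{11}$$

*Step 2: averaging over $Z$.* Fix $\tau\ne1$ and write $\tau=\sigma_{\pm k}$ with $1<k<N/2$. Since $(k,N)=1$, we have $k\ge p_N$.

Colour each $\eta\in\mu_N$ according to whether $\tau\eta\in I$. As $\eta$ goes once around $\mu_N$, the point $\tau\eta$ winds $k$ times, in steps shorter than a half turn. So the colours form exactly $2k$ runs.

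Put independent uniform signs on the $N$ arcs between consecutive points of $\mu_N$, and let $\tau^{-1}Z$ be the set of points where the sign jumps. Then $Z$ is uniformly distributed among the subsets of even cardinality. We may take $\varepsilon_{\tau^{-1}}$ to be half the jump. Summing over each run shows that $\Delta_\tau$ is half the sum of $2k$ independent uniform signs.

The set $Z$ is admissible exactly when $\Delta_\tau$ is odd, which has probability $\frac12$. Each value of $\Delta_\tau$ has probability at most $\binom{2k}k4^{-k}\le k^{-1/2}$. There are at most $\sqrt k/4$ odd integers of modulus at most $\sqrt k/8$. So $|\Delta_\tau|>\sqrt k/8$ for at least half of the admissible sets.

The mean of $|\Delta_\tau|$ over the admissible sets is thus at least $\sqrt{p_N}/16$. Averaging (11) finishes the proof. ∎

**Proposition 10.** $\kappa_1>0$.

*Proof.* Suppose not. Then $\Psi=0$ by Proposition 9. Lemma 8 with $\ell=\ell'=\ell_\nu$ and $j=1$ gives
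$$\lambda\big(T_1(\ell_\nu,v)\big)\to0\qquad\text{for all }v\in F^+.\tag{12}$$

Put $\beta=\beta_1\in F^+$, and consider the functions of one variable
$$\Phi_\sigma=\log|1-\sigma(\beta)|-\log|1-\sigma(\beta)u^4|+R\,\ell_\nu[-\sigma(\beta)s_*].$$
The difference of the first two terms is smooth on $\mathbb T$ and vanishes at $u=1$ and $u=i$. So for a fixed large integer $R$ and all large $\nu$, (8) gives $|\Phi_\sigma|=-\operatorname{sgn}(\sigma\beta)\,\epsilon_*\,\Phi_\sigma$.

Put $g_k=\log|1-\beta_k|-\log^+|\beta_k|$. We have
$$\prod_k(1-\beta_k)=-1,\qquad|\beta_1\beta_3|=\gamma,\qquad1-1/\beta_1=\beta_2^2=\gamma^{-2}.$$
Hence $g_1+g_2+g_3=-\log\gamma$ and $g_1=-2\log\gamma$.

Sum over the three conjugates of $\beta$. By (9), the first two terms of $\Phi_\sigma$ contribute
$$\tfrac12(g_1-g_2-g_3)=-\tfrac32\log\gamma$$
to the integrals in Lemma 7. Their overhead is $\sum_k(\log|1-\beta_k|+\log^+|\beta_k|)=\log\gamma$. Each conjugate occurs $|G|/3$ times, so Lemma 7 yields
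$$\frac{|G|}6\log\gamma\preceq R\,T_1\Big(\ell_\nu,\sum_\sigma|\sigma\beta|\Big)+r_\nu\log2$$
with rational $r_\nu\to0$.

By (12), $\lambda(\log\gamma)=0$. Proposition 4 then shows that $\lambda$ vanishes on $\mathcal R$. Lemma 8 with $\ell=\ell_*$, $\ell'=\ell_\nu$ and $j=n$ gives $\lambda(T_n(\ell_*,v_*))=0$. Thus $\lambda(\mathbf e)=0$, a contradiction. ∎

## 7. From $\ell_\nu$ to polylogarithms

Write $x=O_{\mathbf e}(y)$ if $\pm x\preceq r\mathbf e$ for a rational $r\ll y$. In that case $x\in V$, and $|\lambda(x)|\ll y$ for every state. Choose positive rationals $\delta_\nu\to0$ with $\|\ell_\nu-z\|+c(\ell_\nu)\le\delta_\nu$.

**Proposition 11.** *Fix $v\in F^+$. For each $\nu$ and all $D\ge D_0(\nu,v)$,*
$$T_n(M_D,v)-T_n(\ell_\nu,v)=O_{\mathbf e}(\delta_\nu).$$

The function $M_D$ is singular on $\mathbb T$, so we replace $\mathbb T$ by a nearby curve depending on a large odd integer $b$. Implied constants in this section may depend on $v$. They do not depend on $b$, $D$ or $\nu$ unless indicated.

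### 7.1. The contour

Put
$$X(u)=\frac{2u^b}{1+u^2},\qquad\Gamma=\{u:|X(u)|=1\},\qquad L=\lceil\log b\rceil .$$
For $u=e^{i\theta-\varrho}$, the equation of $\Gamma$ is
$$\sin^2\theta=\psi(\varrho):=\cosh^2\varrho-e^{-2(b-1)\varrho}.$$
We have $\psi<0$ for $\varrho<0$, $\psi(0)=0$, and $\psi'>0$ for $\varrho\ge0$.

Put $\varrho_*=2(\log b)/b$. For large $b$ we have $\psi(\varrho_*)>1$. On $[0,\varrho_*]$ we have $\psi'\le2b$ and, by concavity, $\psi(\varrho)\ge1-e^{-2(b-1)\varrho}\ge\varrho/(2\varrho_*)$. Hence $\Gamma$ is a smooth Jordan curve $\varrho=\varrho(\theta)$ with
$$\frac{\sin^2\theta}{2b}\le\varrho(\theta)\le\frac{4L}b\sin^2\theta.\tag{13}$$

So $\Gamma$ lies in the closed unit disc and meets $\mathbb T$ only at $\pm1$. The map $X:\Gamma\to\mathbb T$ is a $b$-sheeted covering. For $|x|<1$, all $b$ solutions of $X(u)=x$ lie inside $\Gamma$. The form
$$d\omega=\frac{dX}{2\pi iX}=\Big(b-1+\frac{1-u^2}{1+u^2}\Big)\frac{du}{2\pi iu}$$
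is a positive measure of mass $b$ on $\Gamma$, invariant under $u\mapsto-u$. For $k\ge1$, residues give
$$\int_\Gamma X^{\pm k}d\omega=\int_\Gamma u^kd\omega=0,\qquad\int_\Gamma u^{-k}d\omega=i^k+(-i)^k.\tag{14}$$

In this section $\epsilon(u)=\operatorname{sgn}\operatorname{Im}u$ on $\Gamma$, and $\epsilon=\prod_j\epsilon(u_j)$ on $\Gamma^n$. For odd $k\ge1$,
$$\int_\Gamma\epsilon\,\frac{X^k-X^{-k}}{2i}\,d\omega=\frac2{\pi k},\qquad\int_\Gamma\epsilon\,\frac{u^k-u^{-k}}{2i}\,d\omega=\frac{2(b-1)}{\pi k}+\chi_{-4}(k).\tag{15}$$
To see this, note that each integral is twice the integral over the upper arc. On that arc $\arg X$ runs from $0$ to $b\pi$, which gives the first formula.

For the second, move the arc to the upper unit semicircle, indented below $i$. The term $b-1$ in $d\omega$ contributes $(b-1)/(\pi k)$. The other term has principal value zero, because $\sin k\theta\tan\theta$ is odd about $\pi/2$. Its half residue at $i$ contributes $\frac12\sin(k\pi/2)$.

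### 7.2. Jensen's formula on $\Gamma^n$

Let $Q_\alpha$ be Laurent polynomials over $\mathcal O_F$ in $u_1,\dots,u_n,x_1,\dots,x_n$, with all exponents of the $u_j$ in $[-d_\alpha,d_\alpha]$. We evaluate them at $x_j=X(u_j)$ and assume that they do not then vanish identically. Put $\Phi_\sigma=\sum r_\alpha\log|Q_\alpha^\sigma|$ with $r_\alpha\in\mathbb Q$, and put $d=\sum|r_\alpha|d_\alpha$. We claim that
$$\sum_{\sigma\in G}\int_{\Gamma^n}|\Phi_\sigma|\,d\omega^n+\Big[\sum_{\sigma,\alpha}|r_\alpha|\int_{\Gamma^n}\log|Q_\alpha^\sigma|\,d\omega^n+2n|G|\,d\,b^{n-1}\log2\Big]\in\mathcal C.\tag{16}$$
We again call the bracket the overhead.

To prove this, assume $r_\alpha\in\mathbb Z$ and define $U_\pm$ as in Lemma 7. Put
$$P(x,y)=2^{ndb^{n-1}}\prod_u\big(U_+(u,x)+yU_-(u,x)\big),$$
where $u$ runs over the $b^n$ solutions of $2u_j^b-x_ju_j^2-x_j=0$, $1\le j\le n$.

For each $j$, the product is a symmetric Laurent polynomial in the $b$ roots of the $j$-th equation, with exponents bounded in modulus by $d'=db^{n-1}$. By the theorem on symmetric polynomials, multiplication by $(2x_j)^{d'}$ makes it an integral polynomial in the coefficients of that equation. So $P\in\mathcal O_F[x_1^{\pm1},\dots,x_n^{\pm1},y]$. Jensen's formula in $y$ and (2) give (16).

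We need two evaluations of the integrals in the overhead.

**(a)** Suppose $A\in\mathbb Z[z]$ has no zero in $|z|<1$, $\eta\in\mu_N$, and all $k_j>0$. Then
$$\int_{\Gamma^n}\log|A(\eta u^k)|\,d\omega^n=b^n\log|A(0)|.$$
Indeed, $\prod_uA(\eta u^k)$ is a polynomial in $x$ with no zero in the open unit polydisc. By Jensen's formula on complex lines through $0$, its Mahler measure is the logarithm of its modulus at $0$.

**(b)** Let $Y=\prod_jY_j$, where each $Y_j$ is a nonzero power of $u_j$ or of $x_j$, and suppose $|Y|\le2$ on $\Gamma^n$. Expanding the logarithm and using (14) gives
$$\int_{\Gamma^n}\log|2^{a_*}-\eta Y|\,d\omega^n=a_*b^n\log2,$$
unless every $Y_j$ is a negative power of $u_j$. In that case one must add $\sum_{u\in\{\pm i\}^n}\log|1-2^{-a_*}\eta Y(u)|$. After summation over $G$, this extra term lies in a finite subset of $\mathcal R$ that is independent of $b$ and $Y$. So in both cases the sum over $G$ of the integrals is $O_{\mathbf e}(b^n)$.

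### 7.3. Two dominating functions

For $J\ge1$ put
$$q_J(u)=\sum_{\substack{1\le k<2J\\k\text{ odd}}}\frac{u^k-u^{-k}}{2ik}.$$
With absolute constants,
$$\operatorname{sgn}(\sin\theta)\,q_J(e^{i\theta})\asymp\min(1,J|\sin\theta|).\tag{17}$$
By symmetry it suffices to check this for $0\le\theta\le\pi/2$, where $q_J(e^{i\theta})=\int_0^\theta\frac{\sin2J\phi}{2\sin\phi}\,d\phi$. On $[0,\pi/2J]$ this is $\asymp J\theta$. The successive lobes of the integrand alternate in sign and decrease in area. So for $J\ge2$ the later values lie between those at $\pi/J$ and $\pi/2J$. The value at $\pi/J$ is positive and tends to $\frac12\int_0^{2\pi}\frac{\sin\phi}\phi\,d\phi>0$. This proves (17).

Now take $J=\lfloor b/L^2\rfloor$ and define
$$S_0=q_1(u),\qquad W_0=|\sin\theta|,$$
$$S_1=q_J(u)+L^{-3}q_b(x),\qquad W_1=\min(1,J|\sin\theta|)+L^{-3}\min(1,b|\operatorname{Im}x|).$$
On $\Gamma\setminus\{\pm1\}$, with $x=X(u)$ and $\iota\in\{0,1\}$, the following hold uniformly as $b\to\infty$:

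1. $\epsilon S_\iota/W_\iota$ lies within $o(1)$ of a fixed compact subinterval of $(0,\infty)$.
2. $|S_\iota(u^h,x^h)|\ll4^hW_\iota$ for all $h\ge1$.
3. $W_1\gg L^{-3}\min(1,b^2|\sin\theta|)$.

To verify these, note that for $J'\in\{1,J\}$, (13) gives
$$|q_{J'}(u^h)-q_{J'}(e^{ih\theta})|\le hJ'\varrho\,e^{2hJ'\varrho}\ll L^{-1}4^h\sin^2\theta .$$
Together with (17), this proves property 2, and property 1 for $\iota=0$.

If $\operatorname{dist}(\theta,\pi\mathbb Z)\ge1/b$, the first term of $W_1$ is $\gg L^{-2}$. The terms carrying $L^{-3}$ are then negligible, and properties 1 and 3 follow. If $|\theta|<1/b$, then
$$\arg X=(b-1)\theta+\arctan(\tan\theta\tanh\varrho)$$
lies between $(b-1)\theta$ and $b\theta$. So $q_b(x)$ and $q_J(e^{i\theta})$ have the same sign, and $|\operatorname{Im}x|\asymp b|\theta|$. Properties 1 and 3 follow again. The neighbourhood of $\theta=\pi$ is handled by $X(-u)=-X(u)$.

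Put $\Sigma_\iota=\prod_{j\le n}S_\iota(u_j,x_j)$. Its coefficients lie in $i^n\mathbb Q$, so $\Sigma_\iota^{\sigma_h}=\chi_{-4}(h)^n\Sigma_\iota$. Let $t\in\{1,t_1\}$ and $\sigma\in G$. By (5) and property 2,
$$\ell_*[\sigma(t)\Sigma_\iota]=\sigma(t)\Sigma_\iota+O\Big(\sum_{h\ge2}2^{-a_*(h-1)}4^{nh}\prod_jW_\iota(u_j)\Big),$$
with a constant independent of $a_*$. By property 1, if $a_*$ is large enough, then for all large $b$
$$\operatorname{sgn}(\sigma t)\,\epsilon\,\operatorname{Re}\ell_*[\sigma(t)\Sigma_\iota]\gg\prod_jW_\iota(u_j)\qquad\text{on }\Gamma^n.\tag{18}$$
This is the condition on $a_*$ announced in Section 5.

By (15), for odd $h$ we have
$$\int_\Gamma\epsilon\,S_\iota(u^h,x^h)\,d\omega=\frac{a_1}{\pi h}+a_0\,\chi_{-4}(h),$$
with rationals $a_1=O(b)$ and $a_0=O(1)$ that do not depend on $h$. Therefore
$$\int_{\Gamma^n}\epsilon\,\ell_*[\sigma(t)\Sigma_\iota]\,d\omega^n=\sum_{j=0}^n\binom nja_1^ja_0^{n-j}\,T_j(\ell_*,\sigma t)=O_{\mathbf e}(b^n).\tag{19}$$

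The moduli of the coefficients of $\Sigma_0$ sum to $O(1)$, and those of $\Sigma_1$ sum to $O(L^n)$. All exponents of the $u_j$ have modulus less than $2J\le b$. By (13), every monomial has modulus at most $e^{8n/L}\le2$ on $\Gamma^n$. So by (b), the family $\operatorname{Re}\ell_*[\sigma(t)\Sigma_\iota]$ has overhead
$$O_{\mathbf e}(b^n)\ \text{ if }\iota=0,\qquad O_{\mathbf e}(L^nb^n)\ \text{ if }\iota=1.\tag{20}$$

### 7.4. The function to be dominated

From now on $b\asymp D^{10}$, so that $L\asymp\log D$. Put
$$g(z)=i^nv\,(z-z^3),\qquad f=i^nv\Big(\prod_j(u_j-u_j^3)-\prod_j(u_j^3-u_j^9)\Big).$$
Then $f=\sum_{k\in\{1,3\}^n}(-1)^{\#\{j:\,k_j=3\}}g(u^k)$.

On $\Gamma$ we have $|u^h-u^{3h}|\le h|1-u^2|\ll hW_0$. Hence, by (5),
$$|\ell_\nu[f^\sigma]-f^\sigma|\ll\delta_\nu\prod_jW_0(u_j)\qquad\text{on }\Gamma^n.\tag{21}$$
We claim that also
$$|M_D[f^\sigma]-f^\sigma|\ll L^{-n-2}\prod_jW_1(u_j)\qquad\text{on }\Gamma^n.\tag{22}$$

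By (5), $M_D[g^\sigma](z)=\sum_\xi r_\xi\log(1-\xi z)$, where the $\xi$ are roots of unity of order at most $3ND$ and $\sum|r_\xi|\ll D$. This function has the form $H(z)-H(z^3)$, with $H$ a sum of the same type. Since $z\mapsto z^3$ fixes $\pm1$ and is unramified there, $r_1=r_{-1}=0$.

So $\mathcal D(z)=M_D[g^\sigma](z)-g^\sigma(z)$ extends holomorphically to the discs $|z\mp1|\le D^{-3}$, and its derivative there is $O(D^2)$. Combining this with Lemma 6 gives $\mathcal D\ll L^{-4n-2}$ on
$$\mathcal U=\{|z|\le1-D^{-19}\}\cup\{|z-1|\le D^{-3}\}\cup\{|z+1|\le D^{-3}\}.$$

Let $u\in\Gamma^n$, let $|u_j'-u_j|\le2b^{-2}$ for all $j$, and let $k\in\{1,3\}^n$. For large $D$ we have $(u')^k\in\mathcal U$, for the following reasons.

- If some $|\sin\theta_j|\ge D^{-4}$, then (13) gives $1-|u^k|\gg D^{-18}$, whereas $b^{-2}\ll D^{-20}$.
- Otherwise every $u_j'$ is within $O(D^{-4})$ of $\pm1$.

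Thus $M_D[f^\sigma]-f^\sigma=\sum_k\pm\mathcal D(u^k)$ is holomorphic and $O(L^{-4n-2})$ on these polydiscs. It vanishes whenever some $u_j=\pm1$, since the terms then cancel in pairs. Apply Schwarz's lemma in each coordinate that lies within $b^{-2}$ of $\pm1$. This gives the bound
$$O\Big(L^{-4n-2}\prod_j\min(1,b^2|\sin\theta_j|)\Big),$$
and (22) follows from property 3.

### 7.5. Proof of Proposition 11

For $t\in\{1,t_1\}$ and a large fixed integer $R$, consider
$$\Phi_\sigma=\operatorname{Re}\Big(R\delta_\nu\,\ell_*[\sigma(t)\Sigma_0]+L^{-n-1}\ell_*[\sigma(t)\Sigma_1]\pm(M_D-\ell_\nu)[f^\sigma]\Big).$$
By (18), (21) and (22), for large $D$ we have $|\Phi_\sigma|=\operatorname{sgn}(\sigma t)\,\epsilon\,\Phi_\sigma$ almost everywhere on $\Gamma^n$. We apply (16).

By (19) and (20), the first two terms contribute $O_{\mathbf e}((\delta_\nu+L^{-1})b^n)$, overhead included. The last term has $d=O(D)+O_\nu(1)$. By (a), its overhead is $\log2$ times a rational number of size
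$$O(\delta_\nu b^n)+O(Db^{n-1})+O_\nu(b^{n-1}).$$
For $D\ge D_0(\nu,v)$, all these contributions are $O_{\mathbf e}(\delta_\nu b^n)$. Put
$$I_\sigma(b)=\operatorname{Re}\int_{\Gamma^n}\epsilon\,(M_D-\ell_\nu)[f^\sigma]\,d\omega^n .$$
Then (16) reads
$$\pm\sum_\sigma\operatorname{sgn}(\sigma t)\,I_\sigma(b)+O_{\mathbf e}(\delta_\nu b^n)\in\mathcal C .$$
Adding the relations for $t=1$ and $t=t_1$, taken with opposite signs, gives
$$I_1(b)=O_{\mathbf e}(\delta_\nu b^n).\tag{23}$$

The function $(M_D-\ell_\nu)[f]$ is odd in each variable. It is holomorphic near the $n$-th power of the closed region bounded by $\Gamma$. In each variable we may therefore take twice the integral over the upper arc, and move that arc to the real segment from $1$ to $-1$:
$$I_1(b)=\operatorname{Re}\frac1{(-\pi i)^n}\int_{[-1,1]^n}(M_D-\ell_\nu)[f]\,\prod_j\Big(b-\frac{2u_j^2}{1+u_j^2}\Big)\frac{du_j}{u_j}.$$

For fixed $D$ and $\nu$, this is a polynomial in $b$ of degree at most $n$. The Taylor coefficients of $M_D-\ell_\nu$ are $O_{D,\nu}(1/h)$, so we may integrate (5) term by term. For odd $h$ we have $\int_{-1}^1(u^h-u^{3h})\frac{du}u=\frac4{3h}$. Hence the coefficient of $b^n$ is
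$$\big(-\tfrac43\big)^n(1-3^{-n})\big(T_n(M_D,v)-T_n(\ell_\nu,v)\big).$$

With $b_0=2D^{10}+1$, the same coefficient equals the finite difference
$$\frac1{n!\,(2b_0)^n}\sum_{k=0}^n(-1)^{n-k}\binom nkI_1\big((2k+1)b_0\big).$$
By (23), this is $O_{\mathbf e}(\delta_\nu)$. ∎

## 8. Proof of Theorem 1

Write
$$w=\operatorname{Re}\sum_\xi r_\xi\frac{\mathrm{Li}_{n+1}(\xi)}{(\pi i)^n}>0,\qquad r_\xi\in\mathbb Q,\qquad C_w=\sum_\xi|r_\xi| .$$
Choose $N$ divisible by $28$, by the orders of all the $\xi$, and by so many primes that
$$16\,C_w\,p_N^{-1/2}<w.\tag{24}$$
We use the constructions of Sections 5–7 for this $N$. For $v\in F^+$ put
$$\mathcal L(v)=T_n(-\log(1-z),v)=\frac1{\pi^n}\sum_{(h,N)=1}\frac{\sigma_h(v)}{h\,(h^*)^n}.$$

**The number $w$ is a value of $\mathcal L$.** Let $d$ run over the positive integers all of whose prime factors divide $N$. The sum of $d^{-n-1}$ over those $d$ in a given class modulo $N$ is rational, since the powers of each prime are eventually periodic modulo $N$. Hence
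$$v_0=\operatorname{Re}\Big(i^{-n}\sum_\xi r_\xi\sum_d\frac{\xi^d}{d^{n+1}}\Big)\in F^+ .$$
Every positive integer is uniquely of the form $dh$ with $(h,N)=1$. So for $\tau\in G$,
$$\mathcal L(\tau v_0)=\operatorname{Re}\sum_\xi r_\xi\frac{\mathrm{Li}_{n+1}(\tau\xi)}{(\pi i)^n}.$$
In particular $\mathcal L(v_0)=w$. Also $|\mathcal L(\tau v_0)|\le C_w$, because $\zeta(n+1)<\pi^n$.

**The values of $\mathcal L$ lie in $V$.** Regard each $\sigma_d$ as an element of $\operatorname{Gal}(F^+/\mathbb Q)=G$. Then $T_n(M_D,v)=\mathcal L(\Theta_Dv)$, where
$$\Theta_D=\sum_{\substack{d\le D\\(d,N)=1}}\frac{\mu(d)}{d\,(d^*)^n}\,\sigma_d\in\mathbb Q[G].$$
Since $\sum_{d\ge2}d^{-2}<1$, the element $\Theta_D$ is invertible in $\mathbb Q[G]$. Proposition 11, applied to a basis of $F^+$, therefore gives $\mathcal L(F^+)\subset V$. In particular $w\in V$.

**Every state is positive at $w$.** Let $\lambda$ be a state, with $\Psi$ and $\kappa_\tau$ as in Section 6. Proposition 11 gives
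$$\lim_{D\to\infty}\lambda\big(\mathcal L(\Theta_Dv)\big)=\Psi(v)\qquad(v\in F^+).$$
Extend $\lambda\circ\mathcal L$ and $\Psi$ linearly to $F^+\otimes\mathbb R$. The elements $\Theta_D$ converge in $\mathbb R[G]$. By Möbius inversion, the inverse of their limit is $\sum_{(h,N)=1}\sigma_h/(h(h^*)^n)$. Hence
$$\lambda(w)=\sum_{(h,N)=1}\frac{\Psi(\sigma_hv_0)}{h\,(h^*)^n}=\pi^n\sum_{\tau\in G}\kappa_\tau\,\mathcal L(\tau v_0).$$
By Propositions 9 and 10 and by (24),
$$\lambda(w)\ge\pi^n\kappa_1\big(w-16\,C_w\,p_N^{-1/2}\big)>0 .$$

Lemma 3 now gives $w\in\mathcal C$. So $w=(a/K)\,\mathrm m(P_0)$ for positive integers $a,K$ and a nonzero $P_0\in\mathbb Z[x_1,\dots,x_{n+1}]$. The polynomial $P=P_0^a$ satisfies $\mathrm m(P)=Kw$. ∎

## References

[C] T. Chinburg, *Mahler measures and derivatives of L-functions at non-positive integers*, unpublished manuscript, 1984. The conjectures are quoted here from [GT] and [HMR].

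[D] H. Davenport, *On some infinite series involving arithmetical functions (II)*, Quart. J. Math. Oxford 8 (1937), 313–320.

[GT] X. Guo and Z. Tao, *The weak Chinburg conjecture on Mahler measures*, arXiv:2609.14479 (2026).

[HMR] D. Hokken, M. Mehrabdollahei and B. Ringeling, *Relating Mahler measures and Dirichlet L-values: new evidence for Chinburg's conjectures*, arXiv:2603.20820 (2026).

[L] M. N. Lalín, *Mahler measure of some n-variable polynomial families*, J. Number Theory 116 (2006), 102–139; arXiv:math/0412173.

[LNR] M. Lalín, S. S. Nair and S. Roy, *The Mahler measure of a multivariate polynomial family with non-linear degree*, Acta Arith. 216 (2024).

[N] S. S. Nair, *The Mahler measure of a family of polynomials with arbitrarily many variables*, J. Number Theory 275 (2025), 214–272.

[R] G. A. Ray, *Relations between Mahler's measure and values of L-series*, Canad. J. Math. 39 (1987), 694–732.

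[S] C. J. Smyth, *On measures of polynomials in several variables*, Bull. Austral. Math. Soc. 23 (1981), 49–63.
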